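\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\ve}{\mathbf{e}_1}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Acc}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Step}[1]{\medskip\noindent\textbf{Step #1.}\ }

\title{Non-uniqueness of the inviscid limit for shock waves in the compressible Navier--Stokes system with vanishing forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

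\begin{document}
\maketitle

\begin{abstract}
We study the inviscid limit of the three-dimensional barotropic Navier--Stokes system with planar Riemann data, allowing perturbations of the data and of the force that vanish in the energy norm. We show that the self-similar solution of the Euler system is the only possible limit if and only if it contains no shock. In the presence of a shock, however weak, a continuum of other limits is reached by smooth, uniformly bounded solutions whose forces tend to zero uniformly, like a power of the viscosity. These limits are not even weak solutions of the Euler system. In two dimensions we show that sufficiently fast colliding streams can cross each other without forming a shock.
\end{abstract}

\section{Introduction}

The density $\vr$ and the velocity $\vu$ of a viscous barotropic gas obey the Navier--Stokes system
\begin{gather}
\partial_t\vr+\Div(\vr\vu)=0, \label{NS1}\\
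\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\nu\Div\mathbb S(\nabla\vu)+\vr\vf, \label{NS2}
\end{gather}
where $\mathbb S(\nabla\vu)=\nabla\vu+\nabla^t\vu+\mu\Div\vu\,\mathbb I$ with a constant $\mu\ge-2/3$, $\nu>0$ is the viscosity, and $\vf$ is an external force. For $\nu=0$, $\vf=0$ this is the Euler system. We are interested in the limit $\nu\to0$ for the planar Riemann data
\begin{equation}\label{data}
[\vr_0,\vu_0]=\begin{cases}[\vr_L,u_L\ve]&\text{for }x_1\le0,\\ [\vr_R,u_R\ve]&\text{for }x_1>0.\end{cases}
\end{equation}

For these data the Euler system has a standard self-similar solution, built of shocks and rarefaction waves, which we call the \emph{Riemann solution}. Its status in several space dimensions depends on the waves it contains. Feireisl and Kreml \cite{FK} proved that a Riemann solution consisting of rarefaction waves is the only bounded weak solution satisfying the energy inequality; see also Chen and Chen \cite{CC}. If a shock is present, convex integration produces infinitely many such solutions, as shown by Chiodaroli, De Lellis and Kreml \cite{CDK}, Chiodaroli and Kreml \cite{CK}, and Klingenberg and Markfelder \cite{KM}. Selection criteria based on maximal dissipation or least action have been found to fail \cite{CK,Ma,MP}. It is natural to hope that viscosity, which these criteria are meant to imitate, does single out the Riemann solution.

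There is good evidence for this. In one dimension, Kang and Vasseur \cite{KV} showed that weak shocks are stable in the inviscid limit under arbitrary perturbations of small energy, and Chen, Kang and Vasseur \cite{CKV} treated solutions of small variation. In several dimensions, Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} proved convergence to stable shocks for well-prepared data. Uniqueness and stability of a planar shock among two-dimensional inviscid limits is the subject of the recent preprint \cite{CCVW}.

Our aim is to show that in three dimensions \emph{no shock is selected by viscosity in a robust way}. We allow the two kinds of perturbation that are negligible in the energy balance: the initial data converge to \eqref{data} in the energy norm, and the force tends to zero in $L^1(0,T;L^2)$. Rarefaction waves are insensitive to both, by the argument of \cite{FK}. In contrast, for every Riemann solution containing a shock we construct a continuum of different limits. The viscous solutions are smooth and uniformly bounded, the viscosity is constant and isotropic, and the forces are bounded pointwise by a positive power of $\nu$. We stress that they are not zero. The corresponding question for $\vf\equiv0$ is not settled here.

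The key observation is that a thin filament of gas travelling with a shock is pushed forward by the pressure gradient. If it shares the momentum so gained with the surrounding gas, it keeps its speed and increases its mass. A negligible amount of such gas can therefore divert a fixed part of the energy that the shock would dissipate. The process needs a precisely regulated friction between the filament and its surroundings. In three dimensions, this friction can be produced by weak streamwise vortices, and maintaining them takes almost no force.

Several ingredients have a history. Elling \cite{El} observed numerically that a thin filament triggers a macroscopic, self-similar deformation of a planar shock (the ``carbuncle''). Compression spread out by friction against slow gas is Crocco's model of a pseudo-shock \cite{Cr}. Our layered flows obey long-wave equations of the type studied by Benney \cite{Be} and Brenier \cite{Br}. The large response of a shear flow to streamwise vortices is the lift-up effect of Ellingsen and Palm \cite{EP} and Landahl \cite{La}. Shnirelman \cite{Sh} used forces small in $L^1(0,T;L^2)$ to redistribute momentum between the layers of an incompressible parallel flow. Self-similar flows with interpenetrating streams are known in plasma physics, see Gurevich and Pitaevsky \cite{GP}. The proofs below do not use results from these works.

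Section \ref{m} introduces the class of approximations and states the results. In Section \ref{l} we show that the Navier--Stokes system can imitate an arbitrary non-negative eddy viscosity. Section \ref{t} uses this to realize flows of two streams with prescribed friction. The two theorems are proved in Sections \ref{p} and \ref{q}.

\section{Preliminaries, main results}\label{m}

We fix $T>0$ and work in
\[
\Omega=\R\times\T^{d-1},\qquad \T=\R/2\mathbb Z,\qquad d=2,3.
\]
The pressure is supposed to satisfy
\begin{equation}\label{pre}
p\in C^\infty(0,\infty),\qquad p'>0,\qquad p''\ge0,
\end{equation}
which covers $p(\vr)=\vr^\gamma$, $\gamma\ge1$. We take $\vr_L,\vr_R>0$, and assume that the Riemann solution $[\tilde\vr,\tilde u\,\ve](x_1/t)$ contains no vacuum. It then consists of a left wave and a right wave separated by a constant state. Each wave is a shock, a rarefaction wave, or trivial; see \cite{Da}.

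\subsection{Viscous approximations}

The distance between states is measured by the relative energy
\[
\E(\vr,\vu\,|\,r,\mathbf W)=\tfrac12\vr|\vu-\mathbf W|^2+H(\vr)-H'(r)(\vr-r)-H(r),\qquad H(\vr)=\vr\int_1^\vr\frac{p(z)}{z^2}\dd z .
\]
We use the following terminology.

\begin{itemize}
\item An \textbf{approximating family} is a family $[\vr_\nu,\vu_\nu]$, $0<\nu\le\nu_0$, of smooth solutions of \eqref{NS1}, \eqref{NS2} on $[0,T]\times\Omega$ with forces $\vf_\nu$, such that
\begin{equation}\label{app}
\int_\Omega\E\big(\vr_\nu(0),\vu_\nu(0)\,|\,\vr_0,\vu_0\big)\dd x\to0,\qquad
\|\sqrt{\vr_\nu}\,\vf_\nu\|_{L^1(0,T;L^2(\Omega))}\to0
\end{equation}
as $\nu\to0$. For each $\nu$ we require that $\inf\vr_\nu>0$, and that $[\vr_\nu-\vr_0,\vu_\nu-\vu_0]$ and its derivatives belong to $L^\infty(0,T;L^2(\{x_1\ne0\}))$.

\item The family is \textbf{bounded} if $\vr_\nu$, $1/\vr_\nu$, $\vu_\nu$ are bounded uniformly in $\nu$, and if there is $a$, independent of $\nu$, such that $[\vr_\nu,\vu_\nu,\vf_\nu]=[\vr_0,\vu_0,0]$ for $|x_1|\ge a$.

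\item A bounded family \textbf{generates} the functions $[\vr,u,R](t,x_1)$ if $\vr_\nu\to\vr$ in $C([0,T];L^1_{\rm loc})$ and
\[
\vu_\nu\to u\,\ve,\qquad \vr_\nu\vu_\nu\otimes\vu_\nu\to(\vr u^2+R)\,\ve\otimes\ve\qquad\text{weakly-$*$ in }L^\infty .
\]
\end{itemize}

The initial data of a bounded family converge to \eqref{data} strongly in every $L^q$, $q<\infty$. Writing $x=x_1$, the generated functions solve
\begin{equation}\label{Rey}
\partial_t\vr+\partial_x(\vr u)=0,\qquad \partial_t(\vr u)+\partial_x\big(\vr u^2+p(\vr)+R\big)=0 .
\end{equation}
In particular, $[\vr,u\,\ve]$ is a weak solution of the Euler system only if $\partial_xR=0$.

\subsection{Main results}

\begin{Theorem}\label{T1}
Let $d=3$, and let $p$ satisfy \eqref{pre}.
\begin{enumerate}
\item[\rm(i)] If the Riemann solution contains no shock, then every approximating family satisfies
\[
\sup_{0<t\le T}\int_\Omega\E(\vr_\nu,\vu_\nu\,|\,\tilde\vr,\tilde u\,\ve)\dd x\to0\qquad\text{as }\nu\to0 .
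\]
\item[\rm(ii)] If the Riemann solution contains a shock, then there are self-similar functions
\[
[\vr^\lambda,u^\lambda,R^\lambda](x_1/t),\qquad 0\le\lambda<\lambda_0,\qquad\lambda_0>0,
\]
each of which is generated by a bounded approximating family with
\[
\sup_{[0,T]\times\Omega}|\vf_\nu|\le\nu^\kappa,
\]
where $\kappa>0$ is an absolute constant. The densities $\vr^\lambda$ are pairwise distinct. For $\lambda=0$ the limit is $[\tilde\vr,\tilde u,0]$. For $\lambda>0$, the function $R^\lambda$ is a positive constant on a bounded interval of values of $x_1/t$ and vanishes elsewhere, so that the limit is not a weak solution of the Euler system.
\end{enumerate}
\end{Theorem}

In two dimensions there are no streamwise vortices. They are not needed if the gas collides fast enough.

\begin{Theorem}\label{T2}
Let $d=2$, let $p$ satisfy \eqref{pre}, and let $\vr_L,\vr_R>0$. If $u_L-u_R$ is sufficiently large, then there is a bounded approximating family with
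\[
\|\vf_\nu\|_{L^\infty(0,T;L^q(\Omega))}\to0\ \text{ for all }q<\infty,\qquad \nu\int_0^T\!\!\int_\Omega|\nab\vu_\nu|^2\dd x\dd t\to0,
\]
which generates Lipschitz continuous functions $[\vr,u,R](x_1/t)$ with $R\not\equiv0$. Thus no shock appears and no energy is dissipated, although the Riemann solution consists of two shocks.
\end{Theorem}

\begin{Remark}
The initial velocities in our examples contain thin filaments. If one asks only for \eqref{app}, the initial data can be taken exactly planar. Indeed, our densities depend only on $(t,x_1)$. Let $\overline\vu_\nu$ be the average of $u_\nu^1\ve$ over the cross-section. Then
\[
\overline\vu_\nu+\chi(t/\tau)(\vu_\nu-\overline\vu_\nu)
\]
satisfies \eqref{NS1} with the same density, where $\chi$ is smooth and increases from $\chi(0)=0$ to $\chi=1$ on $[1,\infty)$. As $\tau\to0$, the norm in $L^1(0,T;L^2)$ of the additional force tends to $\|(\vu_\nu-\overline\vu_\nu)(0)\|_{L^2}$, which vanishes as $\nu\to0$.
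\end{Remark}

\begin{Remark}
The limits in Theorem \ref{T1}(ii) contain new constant states, so they cannot be obtained by displacing the waves of the Riemann solution. Consequently, in three dimensions no shock satisfies a stability estimate up to shifts that is uniform in $\nu$ and tolerates forces as in \eqref{app}.
\end{Remark}

\section{Layered flows}\label{l}

From now on $x=x_1$, and subscripts $t,x,y,z$ denote partial derivatives. A \emph{layered flow} is a pair of smooth functions $\vr(t,x)>0$ and $U(t,x,y)$, $t\in[0,T]$, $x\in\R$, $y\in\T$, with the following properties. Both are constant for $x\le-a$ and for $x\ge a$, for some $a$; the function $U$ is even in $y$; and its mean $u=\int_0^1U\dd y$ satisfies $\vr_t+(\vr u)_x=0$. We set
\begin{equation}\label{VR}
V=-\frac1\vr\int_0^y\big(\vr_t+(\vr U)_x\big)\dd y',\qquad
\Res[U]=\vr\,(U_t+UU_x+VU_y)+p(\vr)_x .
\end{equation}
The function $V$ is periodic in $y$, vanishes at $y=0,1$, and satisfies $\vr_t+(\vr U)_x+\vr V_y=0$.

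The next proposition says that if the residual $\Res[U]$ has the form of a viscous term with an arbitrary coefficient $A^2\ge0$, then the layered flow is close to a solution of the Navier--Stokes system with a small force.

\begin{Proposition}\label{P1}
Let $[\vr,U]$ be a layered flow, and let $A(t,x,y)$ be a smooth function vanishing for $|x|\ge a$. For $0<\nu\le1$ put $\delta=1/\lceil\nu^{-2/5}\rceil$. Then \eqref{NS1}, \eqref{NS2} with $d=3$ has a smooth solution $[\vr,\vu_\nu]$ with a force $\vf_\nu$ such that
\begin{equation}\label{err}
|\vu_\nu-U\ve|+\big|\vr\vf_\nu-\big(\Res[U]-(A^2U_y)_y\big)\ve\big|\le M\nu^{1/10},\qquad y=x_2/\delta .
\end{equation}
The left-hand side vanishes for $|x|\ge a$. The constant $M$ depends polynomially on the $C^5$ norms of $\vr$, $1/\vr$, $U$, $A$. If $A=0$, the solution is two-dimensional and $\nu|\nabla\vu_\nu|^2\le M\nu^{1/10}$.
\end{Proposition}

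\begin{proof}
\Step{1} Put
\[
\varepsilon=\frac1{\pi\lceil\nu^{-3/5}\rceil},\qquad \theta=\frac{\varepsilon}{\sqrt\nu},\qquad z=\frac{x_3}{\varepsilon}.
\]
Up to absolute factors, $\delta$, $\varepsilon$, $\theta$ equal $\nu^{4/10}$, $\nu^{6/10}$, $\nu^{1/10}$. Define
\[
B=\frac{\sqrt2A}{\vr},\qquad U_1=-\vr BU_y,\qquad U_2=-\frac\vr8\big(B(U_1)_y-B_yU_1\big),
\]
and let $\vu_\nu=(u^1,u^2,u^3)$ be given by
\begin{align*}
u^1&=U+\theta U_1\cos z+\theta^2U_2\cos2z,\\
u^2&=\delta\big(V+\theta^{-1}B\cos z\big),\\
u^3&=-\varepsilon\Big[\Big(\theta^{-1}B_y+\theta\frac{(\vr U_1)_x}{\vr}\Big)\sin z+\theta^2\frac{(\vr U_2)_x}{2\vr}\sin2z\Big].
\end{align*}
This field is $2$-periodic in $x_2$ and $x_3$. In $\Div(\vr\vu_\nu)$ all terms containing $z$ cancel, and what remains is $(\vr U)_x+\vr V_y=-\vr_t$. Hence \eqref{NS1} holds exactly. We define $\vf_\nu$ by \eqref{NS2}. Clearly $|\vu_\nu-U\ve|=O(\theta)$.

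\Step{2} On functions of $(t,x,y,z)$ we have
\begin{align*}
\partial_t+\vu_\nu\cdot\nabla&=\partial_t+u^1\partial_x+V\partial_y+\theta^{-1}\big(B\cos z\,\partial_y-B_y\sin z\,\partial_z\big)+O(\theta)\partial_z,\\
\nu\Delta&=\theta^{-2}\partial_z^2+\nu\delta^{-2}\partial_y^2+\nu\partial_x^2,
\end{align*}
where $\nu\delta^{-2}=O(\theta^2)$. Moreover, $\Div\mathbb S(\nabla\vu_\nu)=\Delta\vu_\nu+(1+\mu)\nabla\Div\vu_\nu$. Since $\Div\vu_\nu=-(\vr_t+u^1\vr_x)/\vr$, we get
\[
\nu\nabla\Div\vu_\nu=O(\nu/\varepsilon)=O(\theta).
\]
The pressure does not depend on $x_2,x_3$, while $u^2,u^3$ and their derivatives in $(t,x,y,z)$ are $O(\delta/\theta)$. Therefore
\[
|f^2_\nu|+|f^3_\nu|=O(\delta\theta^{-3})+O(\theta)=O(\theta).
\]

\Step{3} The first component of the momentum equation reads
\begin{align*}
\vr f_\nu^1={}&\theta^{-1}(\vr BU_y+U_1)\cos z+\Res[U]\\
&+\vr B(U_1)_y\cos^2z+\vr B_yU_1\sin^2z+4U_2\cos2z+O(\theta).
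\end{align*}
The term of order $\theta^{-1}$ vanishes by the choice of $U_1$. The multiples of $\cos2z$ cancel by the choice of $U_2$. What is left of the second line is
\[
\tfrac12\vr\,(BU_1)_y=-\tfrac12(\vr^2B^2U_y)_y=-(A^2U_y)_y ,
\]
and \eqref{err} follows. All remainders are polynomial expressions in derivatives of order at most five of $\vr$, $1/\vr$, $U$, $A$, and they vanish for $|x|\ge a$. Finally, if $A=0$, then $\vu_\nu=(U,\delta V,0)$ and $\nu|\nabla\vu_\nu|^2=O(\nu\delta^{-2})$.
\end{proof}

\section{Two-stream flows}\label{t}

We shall use layered flows in which $U$ takes essentially two values at each point $(t,x)$. Let $\vr>0$, $u$, $\alpha$, $D$ be smooth functions of $(t,x)$. We think of $\alpha$ as the mass fraction of the faster stream, and of $D$ as the difference of the two velocities. The velocities of the streams, the density of the faster one, and the Reynolds stress are
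\begin{equation}\label{not}
w=u+(1-\alpha)D,\qquad \underline w=u-\alpha D,\qquad n=\alpha\vr,\qquad R=\vr\,\alpha(1-\alpha)D^2 .
\end{equation}
The defects in the momentum and mass balances of a stream are measured by
\[
\Acc[w]=w_t+ww_x+p(\vr)_x/\vr,\qquad \M=n_t+(nw)_x .
\]

Fix a smooth non-decreasing function $G$ with $G=0$ on $(-\infty,-1]$ and $G(r)+G(-r)=1$. If $2\beta\le\alpha\le1-2\beta$, where $\beta>0$ is a constant, we define
\begin{equation}\label{prof}
U=u+D(\Theta-\alpha),\qquad \Theta=G\Big(\frac{\alpha-y}{\beta}\Big),\qquad 0\le y\le1,
\end{equation}
and extend $U$ to a smooth even function on $\T$. Note that
\begin{equation}\label{var}
\int_0^1U\dd y=u,\qquad \vr\int_0^1(U-u)^2\dd y=R-c_G\beta\vr D^2,\qquad c_G=\int_\R G(1-G).
\end{equation}

\begin{Lemma}\label{L1}
Suppose that $\vr_t+(\vr u)_x=0$, and let $U$ be given by \eqref{prof}. For $y\in[0,1]$,
\[
\Res[U]=\begin{cases}\vr\,\Acc[w]&\text{if }y\le\alpha-\beta,\\ -D\M\,\Theta_y+O(1)&\text{if }|y-\alpha|\le\beta,\\ \vr\,\Acc[\underline w]&\text{if }y\ge\alpha+\beta.\end{cases}
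\]
The bound $O(1)$ depends on the $C^1$ norms of $\vr,1/\vr,u,\alpha,D$, but not on $\beta$.
\end{Lemma}

\begin{proof}
Outside the middle layer, $U$ equals $w$ or $\underline w$, and $U_y=0$. In general $U=\underline w+D\Theta$, with $\Theta_t=-\alpha_t\Theta_y$ and $\Theta_x=-\alpha_x\Theta_y$. Hence
\[
\Res[U]=D\,\Theta_y\,Q+O(1),\qquad Q=\vr\,(V-\alpha_t-U\alpha_x).
\]
By \eqref{VR}, $\vr V=-y(\vr_t+(\vr w)_x)$ for $y\le\alpha-\beta$, so that $Q=-\M+O(\beta)$ at $y=\alpha-\beta$. Furthermore,
\[
Q_y=-\vr_t-\vr_xU-\vr\,(U_x+\alpha_xU_y)=-\vr_t-\vr_xU-\vr\,(\underline w_x+D_x\Theta)=O(1).
\]
Thus $Q=-\M+O(\beta)$ throughout the layer. Since $\Theta_y=O(1/\beta)$, the claim follows.
\end{proof}

A \emph{two-stream flow with friction} is a quadruple of smooth functions $[\vr,u,\alpha,w]$ on $[0,T]\times\R$ such that:
\begin{itemize}
\item $\vr>0$, $0\le\alpha<1$, and $D=(w-u)/(1-\alpha)\ge0$;
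\item for large $|x|$, the functions $\vr,u$ are constant on each side, $\alpha=0$, and $w=u$;
\item the equations \eqref{Rey} hold with $R$ given by \eqref{not};
\item the following inequalities are satisfied:
\begin{equation}\label{fr}
\Acc[w]\le0,\qquad n\,\Acc[w]+D\M\le0 .
\end{equation}
\end{itemize}
To interpret \eqref{fr}, suppose that mass passes from the slow stream to the fast one at a rate $m_1$, and back at a rate $m_2$, carrying its momentum with it. Then $n\Acc[w]=-m_1D$ and $\M=m_1-m_2$. So \eqref{fr} expresses that $m_1,m_2\ge0$.

\begin{Proposition}\label{P2}
Let $[\vr,u,\alpha,w]$ be a two-stream flow with friction, and let $\mathcal O$ be an open neighbourhood of the support of $w-u$ in $[0,T]\times\R$. For every small $\sigma>0$ there are a layered flow $[\vr,U]$ with mean $u$ and a smooth function $A$, such that $U=u$ and $A=0$ outside $\mathcal O$, and
\begin{gather*}
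\big|\Res[U]-(A^2U_y)_y\big|+\Big|\vr\int_0^1(U-u)^2\dd y-R\Big|\le C\sigma,\\
|U-u|\le D+C\sigma,\qquad \|U\|_{C^5}+\|A\|_{C^5}\le C\sigma^{-N}.
\end{gather*}
Here $C$ is independent of $\sigma$, and $N$ is an absolute constant.
\end{Proposition}

\begin{proof}
\Step{1} We first make the fast stream present everywhere. Choose $\Lambda\ge\sup|w_x|$. Keeping $\vr,u,w$ unchanged, replace $n$ by
\[
n^\sigma=n+\sigma e^{-\Lambda t},
\]
and let $\alpha^\sigma,D^\sigma,R^\sigma,\M^\sigma$ be the corresponding quantities. For small $\sigma$,
\[
\sigma/C\le\alpha^\sigma\le\overline\alpha<1,\qquad \|R^\sigma-R\|_{C^1}\le C\sigma,\qquad D^\sigma=(1+k)D,\quad 0\le k\le C\sigma ,
\]
with $\overline\alpha$ independent of $\sigma$. The choice of $\Lambda$ gives $\M^\sigma\le\M$. Writing $\Acc=\Acc[w]$, we deduce from \eqref{fr} that
\begin{equation}\label{frs}
n^\sigma\Acc+D^\sigma\M^\sigma\le n\Acc+(1+k)D\M\le k\,n|\Acc|\le C\sigma\alpha^\sigma .
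\end{equation}

\Step{2} Let $U^\circ$ be the profile \eqref{prof} formed with $\alpha^\sigma$, $D^\sigma$ and $\beta=\sigma^2$. Put
\[
\Sigma(y)=\int_0^y\Res[U^\circ]\dd y' .
\]
We show that $\Sigma$ is almost non-positive on $[0,1]$. Write $\Res[U^\circ]$ in conservative form and use $V|_{y=0,1}=0$, \eqref{var} and \eqref{Rey}. This yields
\[
\Sigma(1)=\big(R^\sigma-c_G\beta\vr(D^\sigma)^2-R\big)_x=O(\sigma).
\]
By Lemma \ref{L1}, $\Sigma(y)=y\vr\Acc\le0$ for $0\le y\le\alpha^\sigma-\beta$. In the layer $|y-\alpha^\sigma|\le\beta$, the same lemma gives
\[
\Sigma(y)=\Theta\,n^\sigma\Acc+(1-\Theta)\big(n^\sigma\Acc+D^\sigma\M^\sigma\big)+O(\sigma^2)\le C\sigma y ,
\]
where we used \eqref{frs} and $\sigma/C\le\alpha^\sigma\le2y$. Hence
\[
\Sigma(y)-y\Sigma(1)\le C\sigma y\qquad\text{on }[0,\alpha^\sigma+\beta].
\]
On the rest of $[0,1]$ the left-hand side is affine in $y$, and it vanishes at $y=1$. As $\alpha^\sigma+\beta$ stays away from $1$, there is a constant $C_1$, independent of $\sigma$, such that
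\begin{equation}\label{sig}
\Sigma^*:=\Sigma(y)-y\Sigma(1)-C_1\sigma\sin\pi y\le-\sigma\sin\pi y\qquad\text{for }0\le y\le1 .
\end{equation}
The function $\Sigma^*$ is smooth, odd and $2$-periodic in $y$, and $|\Res[U^\circ]-\Sigma^*_y|\le C\sigma$.

\Step{3} Take smooth cut-off functions $0\le\zeta_1,\zeta_2\le1$ of $(t,x)$ with compact support in $\mathcal O$. We require $\zeta_1=1$ on the support of $w-u$, and $\zeta_2=1$ near the support of $\zeta_1$. Set
\[
U=U^\circ+\sigma^3\zeta_2\cos\pi y .
\]
The mean is still $u$. Since $\|U^\circ\|_{C^1}\le C\sigma^{-2}$, we have $|\Res[U]-\Res[U^\circ]|\le C\sigma$.

The profile $U^\circ$ is non-increasing in $y\in[0,1]$. Thus $U_y\le-\pi\sigma^3\sin\pi y$ on $[0,1]$ wherever $\zeta_2=1$. At such points, $-\Sigma^*/\sin\pi y$ and $-U_y/\sin\pi y$ are smooth functions on $\T$, bounded below by $\sigma$ and $\sigma^3$, respectively. Consequently
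\[
A=\zeta_1\sqrt{\Sigma^*/U_y}
\]
is smooth, and $(A^2U_y)_y=\zeta_1^2\,\Sigma^*_y$.

Where $\zeta_1=1$, this differs from $\Res[U]$ by $O(\sigma)$. Where $\zeta_1<1$, we have locally $U^\circ=u$ and $R=0$. There $\Res[U^\circ]=0$ by \eqref{Rey}, and both $\Res[U]$ and $\Sigma^*_y$ are $O(\sigma)$. This proves the estimate of the residual. The bounds on $U-u$ follow from \eqref{prof} and \eqref{var}. Finally, in the formulas for $U$ and $A$ every denominator is bounded below, and every derivative is bounded above, by a fixed power of $\sigma$ times a constant. This gives the $C^5$ bounds.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{p}

\subsection{Rarefaction waves}

Part (i) follows by adding viscosity and force to the argument of \cite{FK}. Let
\[
[r,\mathbf W]=[\tilde\vr,\tilde u\,\ve]\big(x_1/(t+\nu)\big).
\]
This is a Lipschitz solution of the Euler system with $\partial_{x_1}W^1\ge0$ and $\int_\Omega|\nabla\mathbf W|^2\dd x\le C/(t+\nu)$. Put $E(t)=\int_\Omega\E(\vr_\nu,\vu_\nu\,|\,r,\mathbf W)\dd x$. For smooth solutions, the relative energy inequality of \cite{FJN} is the identity
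\begin{align*}
E'={}&-\int_\Omega\Big[\vr_\nu(u^1_\nu-W^1)^2+p(\vr_\nu)-p'(r)(\vr_\nu-r)-p(r)\Big]\partial_{x_1}W^1\dd x\\
&+\nu\int_\Omega\mathbb S(\nabla\vu_\nu):\nabla(\mathbf W-\vu_\nu)\dd x+\int_\Omega\vr_\nu\vf_\nu\cdot(\vu_\nu-\mathbf W)\dd x .
\end{align*}
The first term is non-positive because $p$ is convex. The second is at most $\frac\nu4\int_\Omega\mathbb S(\nabla\mathbf W):\nabla\mathbf W\dd x$, and the third is at most $\sqrt{2E}\,\|\sqrt{\vr_\nu}\vf_\nu\|_{L^2}$. Therefore
\[
\sup_{[0,T]}E\le2E(0)+C\nu\log(1+T/\nu)+2\|\sqrt{\vr_\nu}\,\vf_\nu\|^2_{L^1(0,T;L^2)} .
\]
It remains to remove the shift in time. For reference states in a compact subset of $(0,\infty)\times\R^3$ we have $\vr\le C(1+\E)$, whence
\[
\E(\vr,\vu\,|\,r_1,\mathbf W_1)\le C\,\E(\vr,\vu\,|\,r_2,\mathbf W_2)+C\big(|r_1-r_2|+|\mathbf W_1-\mathbf W_2|\big).
\]
The shift changes the Riemann solution by $O(\nu)$ in $L^1$, and (i) follows from \eqref{app}.

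\subsection{Splitting a shock}

We pass to the specific volume $v=1/\vr$ and put $P(v)=p(1/v)$. By \eqref{pre}, $P'<0<P''$. Consider a shock of the right family joining a state $[v_M,u_M]$ on the left to $[v_R,u_R]$ on the right. This means that $v_M<v_R$, and that the mass flux $j_0>0$ and the speed $s_0$ satisfy
\[
j_0^2=\frac{P(v_M)-P(v_R)}{v_R-v_M},\qquad s_0=u_M+j_0v_M=u_R+j_0v_R .
\]
By strict convexity, $j_0^2>-P'(v_R)$.

We replace this shock by two fronts. The parameters are a speed $S>s_0$, a number $\lambda\ge0$, and a volume $v_m$, close to $s_0$, $0$ and $v_M$, respectively. The leading front has speed $S$ and is described by
\[
J=\frac{S-u_R}{v_R}>j_0,\qquad v_*=v_R-\lambda,\qquad u_*=S-Jv_*,\qquad \Pi_*=P(v_R)+J^2\lambda .
\]
The trailing front is described by
\begin{equation}\label{trail}
j=\sqrt{\frac{P(v_m)-\Pi_*}{v_*-v_m}},\qquad s=u_*+jv_*,\qquad u_m=s-jv_m .
\end{equation}
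As $\lambda\to0$ and $v_m\to v_M$, we have $j\to j_0$ and $s\to s_0<S$. Introduce
\[
R_1(v)=P(v_m)-j^2(v-v_m)-P(v),\qquad R_2(v)=P(v_R)+J^2(v_R-v)-P(v).
\]
Then $R_1(v_m)=R_2(v_R)=0$ and $R_1(v_*)=R_2(v_*)=:R_*$. Since $R_2'(v_R)<0$, we have $R_2>0$ on $[v_*,v_R)$ for small $\lambda$. In particular, $R_*>0$ if $\lambda>0$. By strict concavity, $R_1>0$ on $(v_m,v_*)$. The split shock is
\begin{equation}\label{fan}
[\vr,u,R]=\begin{cases}[1/v_m,\,u_m,\,0]&\text{for }x<st,\\ [1/v_*,\,u_*,\,R_*]&\text{for }st<x<St,\\ [\vr_R,\,u_R,\,0]&\text{for }x>St.\end{cases}
\end{equation}
For $\lambda=0$, $v_m=v_M$ it is the original shock.

\begin{Lemma}\label{L2}
Fix $S>s_0$ sufficiently close to $s_0$, and let $\lambda\ge0$ and $|v_m-v_M|$ be sufficiently small. Then for every $0<\ell\le1/6$ there is a two-stream flow with friction such that:
\begin{itemize}
\item $[\vr,u,R]$ agrees with \eqref{fan} outside the strips $0\le x-st\le6\ell$ and $0\le x-St\le6\ell$;
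\item $w=u$ for $x\le st+\ell$, and for $x\ge a$ with $a$ independent of $\ell$;
\item $\vr$, $1/\vr$, $u$, $D$ are bounded independently of $\ell$.
\end{itemize}
\end{Lemma}

\begin{proof}
\Step{1} We first choose the velocity of the fast stream inside the trailing front. It will be $w=s+\omega(v)$. Its density is then determined by $R=R_1(v)$ and $u=s-jv$. Indeed, \eqref{not} gives
\begin{equation}\label{alpha}
\alpha=\frac{R}{R+\vr(w-u)^2},
\end{equation}
that is,
\[
n(v)=\frac{R_1(v)}{vR_1(v)+(jv+\omega(v))^2}.
\]
Let $n_0$ be this function for $\lambda=0$, $v_m=v_M$, $\omega=0$. It is positive on $(v_M,v_R)$, and $n_0'(v_R)<0$. Fix $v_M<v_1<v_2<v_R$ with $n_0'<0$ on $[v_2,v_R]$. Let $\chi$ be a smooth non-decreasing function with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and set
\[
\omega(v)=(S-s)\,\chi\Big(\frac{v-v_1}{v_2-v_1}\Big)\ge0 .
\]
If $S-s_0$, $\lambda$, $|v_m-v_M|$ are small, then $\omega$ is small and $n$ is close to $n_0$, both in $C^1$. We claim that, in this case,
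\begin{equation}\label{ineq}
\omega\omega'+vP'\le0,\qquad n\,(\omega\omega'+vP')+D\,(n\omega)'\le0\qquad\text{on }[v_m,v_*],
\end{equation}
where $D=(jv+\omega)/(1-\alpha)$ is positive and bounded. The first inequality is clear, as $vP'$ is negative and bounded away from zero. For the second we distinguish three intervals.
\begin{itemize}
\item On $[v_m,v_1]$ we have $\omega=0$.
\item On $[v_1,v_2]$ the function $n$ is bounded away from zero, so the term $nvP'$ dominates those containing $\omega$ or $\omega'$.
\item On $[v_2,v_*]$ the function $\omega$ is constant, and $(n\omega)'=n'\omega\le0$.
\end{itemize}

\Step{2} Put $X=(x-st)/\ell$ and $Y=(x-St)/\ell$, so that $Y\le X$. We define the flow in four consecutive regions. In each of them, $\alpha$ is given by \eqref{alpha} where $R>0$, and $\alpha=0$ elsewhere.
\begin{enumerate}
\item[(a)] For $X\le3$, let $v=v_m$, $u=u_m$, $R=0$, and $w=u_m+(s-u_m)\chi(X-1)$.
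\item[(b)] For $3\le X\le4$, let $v=v_m+(v_*-v_m)\chi(X-3)$, $u=s-jv$, $R=R_1(v)$, and $w=s+\omega(v)$.
\item[(c)] For $X\ge4$, $Y\le6$, let $v=v_*+(v_R-v_*)\chi(Y-5)$, $u=S-Jv$, $R=R_2(v)$, and $w=S$.
\item[(d)] For $Y\ge6$, let $v=v_R$, $u=u_R$, $R=0$, and $w=S-(S-u_R)\chi(x-u_Rt-b)$, where $b=(S-u_R)T+1$.
\end{enumerate}
The pieces fit together smoothly for $0\le t\le T$, and $w\ge u$. In (b) and (c) the difference $w-u$ is bounded away from zero, so $\alpha$ is smooth and bounded away from $1$. The three listed properties are evident.

\Step{3} We check \eqref{Rey} and \eqref{fr}. In (b) the flow is a travelling wave of speed $s$, along which $\vr(u-s)=-j$ and $j^2v+P(v)+R$ are constant. This is equivalent to \eqref{Rey}. The same holds in (c), with $S$ and $J$ in place of $s$ and $j$. In (a) and (d), the functions $\vr,u,R$ are constant.

In (a) and (d) we have $n=\M=0$, and $\Acc[w]$ equals $(w-s)w_x\le0$ and $(w-u_R)w_x\le0$, respectively. In (b),
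\[
\Acc[w]=(\omega\omega'+vP')\,v_x,\qquad \M=(n\omega)'\,v_x,\qquad v_x\ge0,
\]
so \eqref{fr} follows from \eqref{ineq}. In (c) we have $\M=0$ and $\Acc[w]=vP'(v)\,v_x\le0$.
\end{proof}

\subsection{Conclusion}

The reflection $x\mapsto-x$, $U\mapsto-U$ maps layered flows to layered flows and preserves $|\Res[U]-(A^2U_y)_y|$. We may therefore assume that the right wave of the Riemann solution is a shock. Let $[v_M,u_M]$ be the middle state, and fix $S$ as in Lemma \ref{L2}.

\Step{1} \emph{The limits.} The states that can be joined to $[v_L,u_L]$ by a left wave lie on the curve $u=\Phi(v)$, where
\[
\Phi(v)=\begin{cases}u_L-\sqrt{(P(v)-P(v_L))(v_L-v)}&\text{for }v<v_L,\\[1mm] u_L+\int_{v_L}^v\sqrt{-P'}&\text{for }v\ge v_L .\end{cases}
\]
The function $\Phi$ is of class $C^1$, and $\Phi'>0$. By \eqref{trail}, the state $[v_m,u_m]$ lies on this curve if and only if
\[
\Phi(v_m)=u_*+\sqrt{(P(v_m)-\Pi_*)(v_*-v_m)} .
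\]
This holds for $\lambda=0$, $v_m=v_M$, and the right-hand side has a negative derivative in $v_m$. The implicit function theorem provides a solution $v_m(\lambda)$, $0\le\lambda<\lambda_0$, with $v_m(0)=v_M$.

Define $[\vr^\lambda,u^\lambda,R^\lambda]$ by \eqref{fan} for $x>u_mt$. For $x<u_mt$, define it as the left wave joining $[v_L,u_L]$ to $[v_m,u_m]$, with $R^\lambda=0$. This is consistent, because the speeds of the left wave are smaller than $u_m$, and $u_m<s$. Immediately to the left of the line $x=St$ we have $\vr^\lambda=1/(v_R-\lambda)$, so the densities are pairwise distinct. The other properties of the limits stated in the theorem hold by construction.

\Step{2} \emph{Layered approximations.} Fix $\lambda$ and $\ell$. Apply Proposition \ref{P2} to the flow of Lemma \ref{L2}. We obtain a layered flow and a function $A$ that reduce to the constant state $[1/v_m,u_m]$ and to $A=0$ for $x\le u_mt+\ell/2$.

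We complete them in the region $x\le u_mt$ according to the type of the left wave.
\begin{itemize}
\item If it is a shock, we apply Lemma \ref{L2} with $\lambda=0$, and then Proposition \ref{P2}, to its mirror image, and reflect the result back.
\item If it is a rarefaction wave or trivial, we take $A=0$ and the smooth simple wave of the Euler system that joins the same two states and whose characteristic speed is initially non-decreasing and constant outside $[-2\ell,-\ell]$. That speed solves the Burgers equation, so the wave stays smooth and lies within $O(\ell)$ of the centred wave in $L^1$.
\end{itemize}
In either case the left part is the same constant state for $x\ge u_mt-\ell/2$, and the two parts join smoothly.

The result is a layered flow $[\vr,U]$ with mean $u$, and a function $A$, with the following properties for $\sigma\le\sigma(\ell)$. The functions $\vr$, $1/\vr$, $U$ are bounded independently of $\ell$ and $\sigma$. They agree with the data, and $A=0$, for $|x|\ge a$ with a fixed $a$. Moreover,
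\begin{gather}
\big|\Res[U]-(A^2U_y)_y\big|\le C_\ell\sigma,\qquad \|U\|_{C^5}+\|A\|_{C^5}\le C_\ell\sigma^{-N},\label{c1}\\
\sup_{0\le t\le T}\int_\R\Big(|\vr-\vr^\lambda|+|u-u^\lambda|+\Big|\vr\int_0^1(U-u)^2\dd y-R^\lambda\Big|\Big)\dd x\le C\ell+C_\ell\sigma .\label{c2}
\end{gather}
At $t=0$, the limit in \eqref{c2} is to be read as the Riemann data, with $R^\lambda=0$.

\Step{3} \emph{Viscous solutions.} We apply Proposition \ref{P1}. By \eqref{c1}, its constant satisfies $M\le C_\ell\sigma^{-N'}$ with an absolute $N'$. Choose
\[
\kappa=\frac1{20(N'+1)},\qquad \sigma=\nu^{2\kappa}.
\]
Then \eqref{err} and \eqref{c1} give
\[
|\vu_\nu-U\ve|+|\vf_\nu|\le C_\ell\,\nu^{2\kappa}.
\]
Now let $\ell=\ell(\nu)$ tend to zero so slowly that $\sigma\le\sigma(\ell)$ and that all the constants $C_\ell$ above are at most $\nu^{-\kappa}$. Then $|\vf_\nu|\le\nu^\kappa$, and the family is bounded.

By \eqref{c2} at $t=0$, the initial data converge to \eqref{data} in $L^2$, so \eqref{app} holds. Finally, $U$ and $U^2$ are uniformly bounded and periodic in $x_2$ with period $2\delta\to0$. They therefore have the same weak limits as their means in $y$. Together with \eqref{c2}, this shows that the family generates $[\vr^\lambda,u^\lambda,R^\lambda]$. Theorem \ref{T1} is proved. \qed

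\section{Proof of Theorem \ref{T2}}\label{q}

Here we use two streams without friction, governed by
\begin{equation}\label{two}
(n_i)_t+(n_iw_i)_x=0,\qquad (w_i)_t+w_i(w_i)_x+p(\vr)_x/\vr=0,\qquad i=1,2,
\end{equation}
where $\vr=n_1+n_2$. Stream $1$ comes from the left and stream $2$ from the right. We put
\[
\epsilon=\frac1{u_L-u_R},\qquad b_1=w_1-u_L,\qquad b_2=w_2-u_R .
\]

\Step{1} \emph{Simple waves.} We look for a curve of states, parametrized by $r=\sqrt{n_1}\ge0$, along which stream $1$ expands into stream $2$ with the characteristic speed $\xi=w_1-rk$. Write $m=\xi-w_2$, so that
\[
\frac1m=\frac{\epsilon}{1+\epsilon(b_1-b_2-rk)} .
\]
We determine $k>0$ from the equation
\begin{equation}\label{disp}
\frac1{k^2}+\frac{n_2}{m^2}=\frac{\vr}{p'(\vr)},\qquad \vr=r^2+n_2 .
\end{equation}
For $(r,b_1,b_2,n_2)$ in a compact set with $n_2>0$, and for $\epsilon$ near $0$, the implicit function theorem gives a smooth solution $k$. With primes denoting derivatives in $r$, consider the problem
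\begin{equation}\label{ode}
b_1'=-2k,\qquad b_2'=\frac{2rk^2}{m},\qquad n_2'=\frac{2rk^2n_2}{m^2},\qquad [b_1,b_2,n_2]\big|_{r=0}=[b,0,\vr_R],
\end{equation}
where $b$ is a parameter. By \eqref{disp}, its solution satisfies $(p(\vr))'/\vr=2rk^2$. Hence
\[
(w_i-\xi)\,n_i'+n_iw_i'=0,\qquad (w_i-\xi)\,w_i'+(p(\vr))'/\vr=0,\qquad i=1,2 .
\]
Consequently, every solution $r(t,x)$ of $r_t+\xi(r)r_x=0$ gives a solution of \eqref{two}.

For $\epsilon=0$, the problem \eqref{ode} has the global solution $b_2=0$, $n_2=\vr_R$, $b_1=b-2\int_0^rk$, where
\[
rk=\Big(\frac{r^2}{r^2+\vr_R}\,p'(r^2+\vr_R)\Big)^{1/2}.
\]
This quantity is non-decreasing in $r$ by \eqref{pre}, so $\xi'=b_1'-(rk)'\le-2k<0$. For small $\epsilon$ and bounded $b$, the solution therefore exists on $0\le r\le\sqrt{\vr_L}+1$, depends smoothly on $(r,b,\epsilon)$, and still satisfies $\xi'<0$.

\Step{2} \emph{The limit.} As $b$ and $r>0$ vary, the points $[n_1,b_1,n_2,b_2]$ describe a surface in $\R^4$. For $\epsilon=0$ it is a regularly parametrized piece of the plane $\{n_2=\vr_R,\ b_2=0\}$. The mirror construction, in which stream $2$ expands into stream $1$, yields a second surface. For $\epsilon=0$ this one is a piece of the plane $\{n_1=\vr_L,\ b_1=0\}$. The two planes meet transversally at $[\vr_L,0,\vr_R,0]$. Hence the surfaces intersect for small $\epsilon>0$.

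The point of intersection is joined to the pure stream $[n_2,w_2]=[\vr_R,u_R]$ by a centred wave with speeds $u_L+O(1)$. It is joined to the pure stream $[n_1,w_1]=[\vr_L,u_L]$ by a centred wave with speeds $u_R+O(1)$. For small $\epsilon$ these waves do not overlap, and together they form a self-similar solution of \eqref{two}. Since $\xi'\ne0$, it is Lipschitz continuous in $x/t$. Setting
\[
\alpha=n_1/\vr,\qquad D=w_1-w_2,\qquad u=\alpha w_1+(1-\alpha)w_2,
\]
we obtain from \eqref{not} the desired limit $[\vr,u,R]$. Here $R>0$ between the two waves.

\Step{3} \emph{Approximation.} For $\ell>0$, replace the centred waves by smooth simple waves whose initial data are monotone and constant outside $[\ell,2\ell]$ and $[-2\ell,-\ell]$, respectively. This gives a smooth solution of \eqref{two}, for which $\Acc[w]=\Acc[\underline w]=\M=0$. Its functions $[\vr,u,R]$ are within $O(\ell)$ of the limit in $L^1$, uniformly in time.

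Let $\zeta(x)$ be a compactly supported cut-off, independent of $\ell\le1$, that equals $1$ near the region occupied by the waves for $t\le T$. Form the profile \eqref{prof} with the same $\vr$ and $u$, and with
\[
\alpha^\sigma=\sigma+(1-2\sigma)\alpha,\qquad \zeta D,\qquad \beta=\sigma/2
\]
in place of $\alpha$, $D$, $\beta$. We estimate the residual by Lemma \ref{L1}, with constants depending on $\ell$.

Where $\zeta=1$, the modified quantities $\Acc[w]$, $\Acc[\underline w]$, $\M$ are $O(\sigma)$. Where $\zeta\ne1$, the functions $\vr$, $u$, $\alpha$ are locally constant and $\alpha\in\{0,1\}$. There one stream has width $\sigma$ and bounded $\Acc$, while the other has a velocity equal to $u+O(\sigma)$ in $C^1$. Again $\M=O(\sigma)$. As $\Theta_y=O(1/\sigma)$, we conclude that $\Res[U]$ is bounded independently of $\sigma$, and that it is $O(\sigma)$ outside a set of values of $y$ of measure $O(\sigma)$. It vanishes off the support of $\zeta$. Hence
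\[
\sup_{0\le t\le T}\|\Res[U]\|_{L^q(\R\times\T)}\le C_\ell\,\sigma^{1/q}.
\]
Choose $\sigma\le\ell$ so small that the right-hand side is at most $\ell$ for $q=1/\ell$. Apply Proposition \ref{P1} with $A=0$, and let $\ell=\ell(\nu)\to0$ so slowly that $M\nu^{1/10}\to0$. The forces have a fixed compact support, so they tend to zero in $L^\infty(0,T;L^q)$ for every finite $q$. The dissipation also tends to zero. By \eqref{var}, the convergence of the initial data and of the solutions follows as at the end of Section \ref{p}. Theorem \ref{T2} is proved. \qed

\begin{Remark}
We close with a summary for the planar data \eqref{data} without vacuum.
\begin{itemize}
\item If there is no shock, the Riemann solution is unique among bounded admissible weak solutions \cite{FK}, and it attracts every approximating family.
\item If there is a shock, it is not unique among admissible weak solutions (see \cite{KM} for power laws). By Theorem \ref{T1}, in three dimensions it is also not unique among limits of approximating families. By Theorem \ref{T2}, in two dimensions it fails to attract such families when the collision is strong.
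\item Our method leaves open the case $\vf_\nu\equiv0$ and the case of weak shocks in two dimensions. It also does not decide whether the solutions produced by convex integration are themselves limits of approximating families.
\end{itemize}
\end{Remark}

\end{document}
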